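\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\id}{\mathbb{I}}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{Non--uniqueness of piecewise H\"older solutions with a single Lax shock to the compressible Euler equations with smooth initial data}
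\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract:} For the isentropic Euler equations in the plane with $p(\rho)=\rho^\gamma$, $\gamma\ge1$, we construct $C^\infty$ initial data with infinitely many global admissible weak solutions, each of which consists of one Lax shock between two H\"older continuous flows and conserves energy away from that shock. The shock fronts are of class $C^{1,\beta}$ for every $\beta<1$. For planar shocks of moderate strength this is the exact threshold: bounded curvature of the front restores uniqueness. The construction uses the energy saved by corrugating a shock to feed a thin layer of sound waves behind it, and a convex integration scheme built on these waves.

\section{Introduction}

We consider the isentropic Euler system
\begin{equation}\label{eq:Euler}
\de_t\rho+\dv(\rho v)=0,\qquad \de_t(\rho v)+\dv(\rho v\otimes v)+\nabla p(\rho)=0,\qquad (\rho,v)(0,\cdot)=(\rho^0,v^0),
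\end{equation}
for $t>0$ and $(x,y)\in\R^2$, with $p(\rho)=\rho^\gamma$, $\gamma\ge1$, and sound speed $c=\sqrt{p'(\rho)}$. All solutions in this paper are bounded and have density bounded away from zero. A weak solution is \emph{admissible} if
\begin{equation}\label{eq:energy}
\de_tE+\dv F\le0,\qquad E=\tfrac12\rho|v|^2+\rho e(\rho),\quad F=(E+p)v,
\end{equation}
in the sense of distributions, up to $t=0$. Here $e=\rho^{\gamma-1}/(\gamma-1)$, or $e=\log\rho$ if $\gamma=1$.

As long as a Lipschitz solution exists, it is the only admissible one \cite{Daf}. De Lellis and Sz\'ekelyhidi \cite{DLSz} found bounded data with infinitely many admissible solutions. Chiodaroli, De Lellis and Kreml \cite{CDK} obtained Lipschitz data with this property. Chiodaroli, Kreml, M\'acha and Schwarzacher \cite{CKMS} then obtained $C^\infty$ data, for $\gamma=2$ and for a short time past the first singularity. Non--uniqueness is also known for all Riemann data producing a shock \cite{KM} and, globally in time, for a dense set of rough data \cite{BM}.

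The velocities in these works are merely bounded, and it is asked in \cite{CKMS} how regular such solutions can be. Giri and Kwon \cite{GK} construct non--unique admissible solutions of any H\"older exponent below $1/7$, but their data are themselves produced by convex integration. Mao and Qu \cite{MQ} reach every exponent below $1/3$ without imposing \eqref{eq:energy}. Since smooth compression leads to a shock, the natural class in which to ask the question for smooth data is the following.

\begin{definition}
An admissible weak solution is a \emph{single--shock solution} on a time interval $I$ if there is $\varphi\in C^1(I\times\R)$ such that the solution is continuous on each side of the front $\{x=\varphi(t,y)\}$, up to the front, and its left and right traces satisfy the Lax inequalities
\[
v_L\cdot n-\sigma>c_L,\qquad 0<v_R\cdot n-\sigma<c_R,\qquad (\sigma,n)=\frac{(\varphi_t,1,-\varphi_y)}{\sqrt{1+\varphi_y^2}}.
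\]
\end{definition}

In this class the Rankine--Hugoniot conditions hold pointwise, and one might hope for uniqueness. In one dimension strong traces do restore uniqueness for small $BV$ data \cite{CKV} (see \cite{Kr} for what happens without them), and in several dimensions Majda's theory \cite{Maj} applies when the front and the two flows are smooth. Our main theorem shows that uniqueness nevertheless fails. Throughout, $\alpha=1/1000$.

\begin{theorem}\label{t:main}
Let $\gamma\ge1$, $T>0$ and $\delta_0>0$. There are data $(\rho^0,v^0)\in C^\infty(\R^2)$, a time $T_1\in(T,T+\delta_0)$ and infinitely many admissible weak solutions to \eqref{eq:Euler} on $[0,\infty)\times\R^2$ with the following properties.
\begin{itemize}
\item[(i)] They are $C^\infty$ for $t<T$, coincide for $t\le T_1$, and are pairwise different on $(0,T+\delta_0)$.
\item[(ii)] Each is a single--shock solution on $(T,\infty)$. Its front is $C^\infty$ for $t\ne T_1$, and is $C^{1,\beta}_{\rm loc}$ for every $\beta<1$.
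\item[(iii)] On each side of the front, and up to it, each is locally $C^\alpha$ in space and time for $t>T$.
\item[(iv)] Away from the front, \eqref{eq:energy} holds with equality.
\end{itemize}
\end{theorem}

Adding dummy variables gives the same result in every dimension $d\ge2$. The regularity of the front in (ii) is the best one can expect, as the model case of a planar shock shows. Write $U=(\rho,m)$ with $m=\rho v$. Up to symmetries, a \emph{planar Lax shock} is the stationary solution equal to $U_\pm=(\rho_\pm,\rho_\pm u_\pm,0)$ for $\pm x>0$, where
\begin{equation}\label{eq:planar}
\rho_-<\rho_+,\qquad \rho_-u_-=\rho_+u_+>0,\qquad \rho_-u_-^2+p_-=\rho_+u_+^2+p_+ .
\end{equation}
It satisfies $u_->c_-$ and $u_+<c_+$.

\begin{theorem}\label{t:planar}
Take a planar Lax shock as initial datum, and let $T_*>0$.
\begin{itemize}
\item[(a)] There are infinitely many $y$--periodic single--shock solutions on $[0,T_*]$ whose fronts are $C^{1,\beta}$ for every $\beta<1$. They are $C^\alpha$ on each side of the front and satisfy (iv).
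\item[(b)] If $u_-^2<3c_+^2+u_+^2$, the planar shock is the only $y$--periodic single--shock solution on $[0,T_*]$ with $\varphi_{yy}\in L^\infty$.
\end{itemize}
\end{theorem}

The condition in (b) holds whenever $\rho_+/\rho_-\le3\gamma-1$. We do not know whether it is needed. The exponent $\alpha$ has not been optimized, and our method does not reach the Onsager exponent $1/3$.

The mechanism is as follows. An oblique shock dissipates less than a normal one, so a corrugated front lets some extra energy through. In a continuous solution the oscillations storing this energy are small, and we make them vanish at the front. Vortical oscillations of this kind would be swept downstream. But the flow behind a Lax shock is subsonic, so sound waves can hold their energy in place. We therefore build the solutions mainly from sound waves. A single sound wave interacts resonantly with itself, and we make this error small by superposing many waves with random phases.

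Several ingredients are borrowed. The smooth wave collapsing to a jump of finite size comes from \cite{CKMS}. The energy flux was treated as an unknown of the relaxed system in \cite{GeKo,Mar}. The iteration with frozen coefficients descends from \cite{Nash,DLSz2}, the potentials in Lemma \ref{l:loc} from \cite{Rai}, and the use of random phases from \cite{SZ}. Theorem \ref{t:planar}(b) combines the relative energy method \cite{Daf} with the normal modes of \cite{Maj}.

In Section \ref{s:cw} we construct a smooth compression wave which turns into a given planar shock. Section \ref{s:ss} contains the convex integration and reduces the problem to finding one subsolution. That subsolution is built in Section \ref{s:ex}, which proves Theorems \ref{t:main} and \ref{t:planar}(a). Section \ref{s:un} proves Theorem \ref{t:planar}(b).

\begin{remark}
We write $S(U)=m\otimes m/\rho+p\id$, $N(U)=(S,E,F)(U)$ and
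$\TT(U)=\left(\begin{smallmatrix}\rho&m^T\\ m&S\end{smallmatrix}\right)$.
With $\Div$ the divergence in $\zz=(t,x,y)$, the system reads $\Div\TT(U)=0$, $\Div(E,F)(U)\le0$. We set $[\rho]=\rho_+-\rho_-$ and $[p]=p_+-p_-=u_+u_-[\rho]$. We use freely the classical fact that a jump satisfying the Rankine--Hugoniot and Lax conditions dissipates energy \cite{Daf}.
\end{remark}

\section{Smooth compression wave}\label{s:cw}

In this section solutions depend only on $(t,x)$ and have $v_2=0$. We prescribe the shock first and recover the flow from it in characteristic coordinates.

\begin{lemma}\label{l:cw}
Let $U_\pm$ satisfy \eqref{eq:planar} and let $T,\delta_0>0$. There are $T_1\in(T,T+\delta_0)$, $d_0>0$ and an admissible solution $U^c$ on $[0,\infty)\times\R$ such that
\begin{itemize}
\item[(i)] $U^c$ is $C^\infty$ for $t<T$;
\item[(ii)] for $t>T$ it is a single--shock solution with a $C^\infty$ front, locally Lipschitz up to the front on each side;
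\item[(iii)] $U^c=U_-$ for $x<\min\{0,(u_--c_-)(t-T_1)\}$, and $U^c=U_+$ for $t\ge T_1$, $0<x<d_0$.
\end{itemize}
\end{lemma}

\begin{proof}
We let the wave collapse at the origin and translate at the end. Let $h'(\rho)=c/\rho$, $w=v_1-h(\rho)$, $z=v_1+h(\rho)$ and $\lambda_{1,2}=v_1\mp c$. For Lipschitz functions the system says that $w$ is transported with speed $\lambda_1$ and $z$ with speed $\lambda_2$. Moreover $\de_w\lambda_1=\de_z\lambda_2=(\gamma+1)/4$.

\emph{The states on the shock.} Choose smooth functions $\rho_L<\rho_R$ of $r\ge0$, the first nonincreasing and the second nondecreasing, with $\rho_L'(0)<0<\rho_R'(0)$ and $(\rho_L,\rho_R)=(\rho_-,\rho_+)$ for $r\ge1$. Give the left state the invariant $z_-=z(U_-)$, and join it to the right state by a Lax shock of the first family, with speed $\sigma(r)$ and mass flux $J$. For $r\ge1$ this is the given planar shock. The right state has $z=z_--\Theta$, where
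\[
\Theta=\sqrt{(p_R-p_L)(\rho_L^{-1}-\rho_R^{-1})}-h(\rho_R)+h(\rho_L),
\]
\[
\frac{\de\Theta}{\de\rho_R}=\frac{(J-\rho_Rc_R)^2}{2J\rho_R^2}>0,\qquad
\frac{\de\Theta}{\de\rho_L}=-\frac{(J-\rho_Lc_L)^2}{2J\rho_L^2}<0 .
\]
Hence its invariants $z(r)$ and $w(r)=z(r)-2h(\rho_R)$ are nonincreasing, with negative derivatives at $0$, and $z(0)<z_-$. The invariant $w_L(r)=z_--2h(\rho_L)$ is nondecreasing, with $w_L'(0)>0$ and $w_L(0)>w(0)$. Extend $z$ smoothly to $[-1,0]$ with $z'<0$ there and $z(-1)=z_-$.

\emph{The flow behind the shock.} Take $\tau\in C^\infty(\R)$ with $\tau=0$ for $r\le0$, $\tau'>0$ for $r>0$, $\tau(2)<\delta_0$ and $\tau(\infty)=\infty$. To a point $(r,s)$ with $r\ge0$, $-1\le s\le r$, assign the state with invariants $w(r),z(s)$. Its density is bounded and at least $\rho_R(r)$. We seek $t,x$ with $x_r=\lambda_2t_r$ and $x_s=\lambda_1t_s$. The compatibility condition is the linear equation
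\begin{equation}\label{eq:hod}
2c\,t_{rs}=\tfrac{\gamma+1}4\big(|z'(s)|\,t_r-|w'(r)|\,t_s\big).
\end{equation}
On the diagonal $s=r$ prescribe
\[
t=\tau,\qquad t_r=\tau'\,\frac{\sigma-\lambda_1}{2c},\qquad t_s=\tau'\,\frac{\lambda_2-\sigma}{2c},
\]
so that its image moves with speed $\sigma$. Extend the coefficients smoothly to $r<0$. This Cauchy problem has a smooth solution on $\{-1\le s\le r\}$, which vanishes for $r\le0$. We normalize $x=0$ there, so $t$ and $x$ are flat at $r=0$.

Read \eqref{eq:hod} as an ordinary differential equation for $t_r$ with $s$ decreasing, and for $t_s$ with $r$ increasing, both starting on the diagonal. In these directions the coupling coefficients are nonnegative, and so are the data, by the Lax inequalities. Picard iteration gives $t_r,t_s\ge0$. The same equations then give, for $r>0$, that $t_r\ge c_0\tau'(r)$ with $c_0>0$ and that $t_s>0$; for $s\le0$ the latter uses $z'<0$.

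Therefore each level set $\{t=t_0\}$, $t_0>0$, is a graph over $-1\le s\le\tau^{-1}(t_0)$, and $dx/ds=-2c\,t_s<0$ along it. So $(r,s)\mapsto(t,x)$ is a diffeomorphism from $\{r>0\}$ onto the region between the shock and the image $\Gamma$ of $\{s=-1\}$. It defines a smooth solution there.

\emph{The rest of the flow.} Elsewhere set $z=z_-$ and let $w$ be constant on lines of slope $\lambda(w)=\lambda_1(w,z_-)$. We draw three families of lines backward in time: from the shock with the values $w_L(r)$, from the origin with the values in $[w(0),w_L(0)]$, and from $\Gamma$ with the values $w(r)$. At a fixed time $t$, the $r$--derivatives of the positions in the first and third families are
\[
(\sigma-\lambda(w_L))\tau'+\lambda'w_L'\,(t-\tau)<0,\qquad 2c\,t_r(r,-1)+\lambda'w'\,(t-t(r,-1))>0 .
\]
Thus the three families foliate the remaining region. For $t<0$ the position is $\lambda(w)t$ in the middle family, and differs from $\lambda(w)t$ by a flat function of $r$ in the other two. Since $w$ is a regular parameter near $r=0$, the solution is $C^\infty$ for $t<0$.

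The solution is bounded, so the origin contributes nothing to the weak formulation. It equals $U_-$ on the lines of the first family with $r\ge1$, and $U_+$ on the image of $\{1\le s\le r\}$. Translating, we obtain the lemma with $T_1=T+\tau(2)$.
\end{proof}

\section{Subsolutions}\label{s:ss}

An \emph{extended state} is a pair $Z=(U,\bar N)$, where $\bar N=(\bar S,\bar E,\bar F)$ consists of a symmetric matrix, a number and a vector. Its \emph{defect} is
\[
D=(R,k,Q):=\bar N-N(U).
\]
Let $\bar\TT$ be the matrix $\TT$ with $\bar S$ in place of $S$. Conservation of mass, momentum and energy becomes the linear system $\LL(\de)Z=0$, where
\[
\LL(K)Z=\big(\bar\TT K,\ (\bar E,\bar F)\cdot K\big),\qquad K=(K_0,K')\in\R\times\R^2 .
\]
If $\gamma=2$, then $E=\frac12\tr S$ identically. In that case we require $\bar E=\frac12\tr\bar S$ of all extended states and $k=\frac12\tr R$ of all defects. We denote the resulting linear spaces by $\mathcal Z$ and $\mathcal V$. For $\gamma\neq2$ there is no constraint.

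The symbol of the linearized Euler system is $\A_U(K)r=(\TT'(U)r)K$, and
\begin{equation}\label{eq:det}
\det\A_U(K)=(K_0+v\cdot K')\big((K_0+v\cdot K')^2-c^2|K'|^2\big).
\end{equation}
Since $(E,F)$ is an entropy pair, we have
\begin{equation}\label{eq:ent}
\begin{split}
(E,F)'r\cdot K&=E'\cdot\A_U(K)r,\\
(E,F)''[r,\tilde r]\cdot K-E'\cdot\TT''[r,\tilde r]K&=E''[\A_U(K)r,\tilde r]=E''[r,\A_U(K)\tilde r].
\end{split}
\end{equation}
The second line is the derivative of the first. We use two kinds of \emph{modes} $(r,\xi,V)$ at a state $U$. The \emph{sound mode} in the direction $n\in\mathbb S^1$ is
\[
r=\tfrac{\sqrt{2\rho}}{c}(1,v+cn),\quad \xi=(-v\cdot n-c,n),\quad V(U,n)=(R,1,Rv+v+cn),\quad R=n\otimes n+\tfrac{\gamma-1}2\id ,
\]
and the \emph{shear mode} is
\[
r=2\sqrt\rho\,(0,e_2),\quad \xi=(-v_1,e_1),\quad V_0(U)=(R,1,Rv+v),\quad R=2e_2\otimes e_2 .
\]
In both cases a direct computation gives $\A_U(\xi)r=0$ and $N''(U)[r,r]=4V$.

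Fix the state $U_+$ of \eqref{eq:planar}, with velocity $v_+=(u_+,0)$. Because $u_+<c_+$, there are $b_*>0$ and a smooth function $f_*>0$ on $\mathbb S^1$, even in $n_2$, with
\[
\int f_*\,dn+b_*=1,\qquad c_+\int f_*\,n\,dn=-v_+ .
\]
For instance, take $b_*<1-u_+/c_+$ and a multiple of a Poisson kernel. Then
\begin{equation}\label{eq:Dstar}
D_*:=\int f_*V(U_+,n)\,dn+b_*V_0(U_+)=(R_*,1,R_*v_+),\qquad R_*\text{ diagonal}.
\end{equation}
This is the defect of a population of waves whose energy does not drift with the flow.

\begin{lemma}\label{l:dec}
There is $\theta>0$ such that, if $|U-U_+|\le\theta$, $D\in\mathcal V$ and $|D-kD_*|\le\theta k$, then $D=\int fV(U,n)\,dn+bV_0(U)$ with $f,b\ge0$ and $\|f\|_{C^1}+b\le Ck$.
\end{lemma}

\begin{proof}
As $q$ runs through the trigonometric polynomials of degree at most two, $\int qV(U,n)\,dn$ runs through the hyperplane $\{\tr R=\gamma k\}$. This hyperplane is $\mathcal V$ if $\gamma=2$, and it does not contain $V_0(U)$ otherwise. So $(q,b)\mapsto\int qV\,dn+bV_0$ maps onto $\mathcal V$, with a right inverse bounded uniformly for $U$ near $U_+$. Use it to correct $(kf_*,kb_*)$.
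\end{proof}

We also take $\theta<\rho_+/4$. The next lemma is our convex integration statement. We write $[\,\cdot\,]_{1/2}$ for the H\"older seminorm of exponent $1/2$.

\begin{lemma}\label{l:CI}
There is $\delta_*>0$ with the following property. Let $\Omega\subset\R^3$ be open and let $Z:\overline\Omega\to\mathcal Z$ satisfy
\begin{equation}\label{eq:CIhyp}
[Z]_{1/2}\le1,\quad |U-U_+|\le\tfrac\theta2,\quad 0\le k\le\delta_*,\quad |D-kD_*|\le\tfrac\theta2k,\quad k=0\text{ on }\de\Omega .
\end{equation}
Then there is $Z'\in C^\alpha(\R^3;\mathcal Z)$, vanishing outside $\Omega$, such that $\LL(\de)Z'=0$, $|Z'|\le\theta/2$, and $Z+Z'$ has zero defect in $\Omega$. If $\Omega$ and $Z$ are $2\pi$--periodic in $y$, so is $Z'$.
\end{lemma}

\subsection{Proof of Lemma \ref{l:CI}}

Constants depend only on $\gamma$ and $U_+$. We begin with two algebraic facts.

\begin{lemma}\label{l:loc}
Let $|K|\ge1$, $\lambda h\ge1$, $\hat Z\in\mathcal Z$, $\omega\in\R$, and let $|\nabla^j\zeta|\le C_jh^{-j}$ for all $j$. There is a smooth $\mathcal Z$--valued solution of $\LL(\de)Z'=0$, supported in $\operatorname{supp}\zeta$, with
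\[
|Z'-\zeta\hat Z\cos(\lambda K\cdot\zz+\omega)|\lesssim\frac{|\hat Z|}{\lambda h}+|\LL(K)\hat Z|,\qquad |\nabla Z'|\lesssim\lambda|K||\hat Z| .
\]
\end{lemma}

\begin{proof}
The map $\LL(K):\mathcal Z\to\R^4$ is onto for $K\ne0$. So $d(K)=\det(\LL\LL^*)\simeq|K|^8$. The polynomial $\mathbb P(K)=d\,\id-\LL^*\operatorname{adj}(\LL\LL^*)\LL$ is homogeneous of degree $8$, and $\mathbb P/d$ is the orthogonal projection onto $\ker\LL(K)$. Take
$Z'=\lambda^{-8}d(K)^{-1}\Re\,\mathbb P(\de)\big(\zeta\hat Ze^{i(\lambda K\cdot\zz+\omega)}\big)$
and apply the Leibniz rule.
\end{proof}

\begin{lemma}\label{l:pair}
Take two modes at $U$ and let $K=\mu\xi+\tilde\mu\tilde\xi$. If $\A_U(K)\hat U=-\TT''[r,\tilde r]K$, then $\hat Z=(\hat U,N'\hat U+N''[r,\tilde r])$ lies in $\mathcal Z$ and $\LL(K)\hat Z=0$. For two shear modes one may take $\hat U=0$.
\end{lemma}

\begin{proof}
All derivatives of $U\mapsto(U,N(U))$ take values in $\mathcal Z$. The first three components of $\LL(K)\hat Z$ vanish by assumption. By \eqref{eq:ent}, the last one equals
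\[
E''[\A_U(K)r,\tilde r]=\mu E''[\A_U(\xi)r,\tilde r]+\tilde\mu E''[r,\A_U(\tilde\xi)\tilde r]=0 .
\]
For two shear modes, $S''[r,\tilde r]$ is a multiple of $e_2\otimes e_2$ and $K'$ is parallel to $e_1$.
\end{proof}

The proof of Lemma \ref{l:CI} iterates the following statement.
\begin{itemize}
\item[(STEP)] Let $\delta\le\delta_*$, $\Lambda\ge1$ and $\vartheta\le\theta$. Suppose $[Z]_{1/2}\le\Lambda$, $|U-U_+|\le\theta$, $0\le k\le\delta$, $|D-kD_*|\le\vartheta k$, and $k=0$ on $\de\Omega$. Then there is a smooth solution of $\LL(\de)Z'=0$, supported in $\Omega$, with $|Z'|\le\delta^{2/5}$ and $[Z']_{1/2}\le\frac12\Lambda\delta^{-3}$, such that the defect $\tilde D$ of $Z+Z'$ satisfies
\[
0\le\tilde k\le\delta^{1.02},\qquad|\tilde D-\tilde kD_*|\le(\vartheta+\delta^{0.005})\tilde k .
\]
\end{itemize}
Indeed, put $\delta_1=\delta_*$, $\delta_{q+1}=\delta_q^{1.02}$ and $\Lambda_q=(\delta_1/\delta_q)^{150}$, so that $\Lambda_{q+1}=\Lambda_q\delta_q^{-3}$. If $\delta_*$ is small, then $\sum\delta_q^{0.005}\le\theta/2$ and (STEP) can be applied indefinitely. The defects tend to zero uniformly. By interpolation,
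\[
\|Z_q'\|_{C^\alpha}\lesssim\delta_q^{\frac25(1-2\alpha)-153\cdot2\alpha}\le\delta_q^{0.09},
\]
so $Z'=\sum Z_q'$ has the required properties. It remains to prove (STEP).

\emph{Cubes.} Set $\delta'=\frac12\delta^{1.02}$ and $M=\lceil\delta^{-1/16}\rceil$. Choose $h\simeq\delta^4\Lambda^{-2}$ with $\pi/h\in\mathbb N$, and let $\lambda=1/(\delta h)$. Fix $\chi\in C_c^\infty((-1,1)^3)$ with $\sum_{l\in\Z^3}\chi^2(\cdot-l)=1$, and put $\chi_l=\chi(\cdot/h-l)$. On the part of $\overline\Omega$ in the cube $hl+[-h,h]^3$, both $Z$ and $D$ oscillate by $O(\delta^2)$.

Call $l$ \emph{active} if $hl\in\Omega$ and $k(hl)>\delta'$. Active cubes lie in $\Omega$, because $k=0$ on $\de\Omega$. For active $l$ let
\[
U_l=U(hl),\qquad s_l=\delta'/k(hl),\qquad D_l=(1-s_l)D(hl).
\]
For the other $l$ let $s_l=1$ and $D_l=0$. Put $s=\sum\chi_l^2s_l$. Then $sk\le\delta'+C\delta^2$ in $\Omega$, and $s=1$ outside the active cubes. On the active cubes,
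\begin{equation}\label{eq:s}
sk\ge\delta'-C\delta^2,\qquad D-\sum\chi_l^2D_l=sD+O(\delta^2).
\end{equation}

\emph{Waves.} Give each cube a colour $o\in\{1,\dots,8\}$ according to $l$ modulo $2$. Different overlapping cubes have different colours. For active $l$ let $f_l,b_l$ be given by Lemma \ref{l:dec} for $U_l,D_l$. We attach to the cube the following modes at $U_l$, each with a frequency factor $\mu$ and an amplitude $a\ge0$:
\begin{itemize}
\item for $1\le j\le8M$ with $j\equiv o$ modulo $8$, the sound mode whose direction $n_j$ has angle $2\pi j/(8M)$, with $\mu=j$ and $a^2=2\pi f_l(n_j)/M$;
\item the shear mode, with $\mu=24M+o$ and $a^2=b_l$.
\end{itemize}
Index all these waves by $I$, and let $\chi_I,U_I$ be the cutoff and the state of the cube of $I$. Put $K_I=\mu_I\xi_I$ and $\phi_I=\lambda K_I\cdot(\zz-hl)+\omega_I$. For the waves of one cube,
\begin{equation}\label{eq:amp}
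\sum a_I\lesssim(M\delta)^{1/2},\qquad\sum a_I^2V_I=D_l+O(\delta/M).
\end{equation}
The phases $\omega_I$ can be chosen so that on this cube
\begin{equation}\label{eq:random}
\Big|\sum_{I\text{ sound}}a_I^2V_I\cos2\phi_I\Big|\lesssim\delta M^{-9/20}.
\end{equation}
To see this, take them independent and uniform in $[0,2\pi]$. At a given point the sum has $M$ independent centred terms of size $O(\delta/M)$. By Hoeffding's inequality it exceeds $\delta M^{-9/20}$ with probability at most $C\exp(-M^{1/10}/C)$. Its Lipschitz constant is $O(\delta\lambda M)$, so it suffices to control it on a net of mesh $\delta/(\lambda M)$. Such a net has $O(\delta^{-7})$ points, and a union bound gives \eqref{eq:random} for small $\delta$. In the periodic case we make all choices periodically in $l$.

\emph{Interactions.} Consider an ordered pair $I,J$ of waves with overlapping cutoffs, together with a sign. Exclude $I=J$, except for a shear wave with the sign $+$. If $I\ne J$, then $\mu_I$ and $\mu_J$ are different integers. So in all cases $1\le|K_I\pm K_J|\lesssim M$.

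Evaluate both modes at $U_I$, and let $K$ be the resulting sum or difference of frequencies. It differs from $K_I\pm K_J$ by $O(M\delta^2)$. For two sound modes, \eqref{eq:det} gives
\[
|\det\A_{U_I}(K)|=2c^3|\mu_I\pm\mu_J|\,\mu_I\mu_J\,(1-n_I\cdot n_J)\gtrsim M^{-2}.
\]
For a sound mode with factor $\mu$ and a shear mode, $|K_0+v\cdot K'|=c\mu$ and $|K'|\ge2\mu$, so $|\det\A_{U_I}(K)|\gtrsim1$. Hence in every case Lemma \ref{l:pair} and Cramer's rule provide a vector $\hat Z_{IJ}^\pm=O(M^5)$. Define
\[
Z^\flat=\sum_I\chi_Ia_I\big(r_I,N'(U_I)r_I\big)\cos\phi_I+\frac14\sum_{I,J,\pm}\chi_I\chi_Ja_Ia_J\hat Z_{IJ}^\pm\cos(\phi_I\pm\phi_J),
\]
where the second sum runs over the triples just described. By \eqref{eq:amp}, the first sum is $O(\delta^{15/32})$ and the second is $O(M^6\delta)=O(\delta^{5/8})$.

Apply Lemma \ref{l:loc} to each term, and let $Z'$ be the sum of the results. Then $Z'-Z^\flat=O(\delta^{47/32})$, and
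\[
|Z'|\lesssim\delta^{15/32},\qquad[Z']_{1/2}\lesssim\delta^{15/32}(\lambda M)^{1/2}\lesssim\Lambda\delta^{-2.1}.
\]

\emph{The new defect.} Write $Z'=(U',\bar N')$. Taylor's formula gives
\[
\tilde D=D+\big(\bar N'-N'(U)U'\big)-\tfrac12N''(U)[U',U']+O(|U'|^3).
\]
Up to errors $O(\delta^{15/32+5/8})=O(\delta^{1.09})$, we may replace $Z'$ by $Z^\flat$, keep only the first sum in the quadratic term, and replace $U$ and $U_J$ by $U_I$ in the term indexed by $I$ or by $I,J$. The quadratic term then becomes
\[
\tfrac12N''[U',U']=\frac14\sum\chi_I\chi_Ja_Ia_JN''[r_I,r_J]\cos(\phi_I\pm\phi_J)+O(\delta^{1.09}),
\]
summed over all triples. The linear term is the same sum without the excluded triples. Therefore
\[
\tilde D=D-\sum_I\chi_I^2a_I^2V_I-\sum_{I\text{ sound}}\chi_I^2a_I^2V_I\cos2\phi_I+O(\delta^{1.09})=sD+O(\delta^{1.028})
\]
on the active cubes, by \eqref{eq:s}--\eqref{eq:random}. There $sk=\delta'+O(\delta^2)$, so the error is $O(\delta^{0.008})\,sk$. Elsewhere $\tilde D=D=sD$. This proves (STEP) for small $\delta_*$, and with it Lemma \ref{l:CI}. \qed

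\subsection{From subsolutions to solutions}

\begin{definition}\label{d:sub}
A \emph{layer subsolution} on a time interval consists of a $C^1$ front $\{x=\varphi(t,y)\}$, an open set $\Omega\subset\{x>\varphi\}$ and a bounded $\mathcal Z$--valued function $Z$, with density bounded away from zero, such that
\begin{itemize}
\item[(i)] $Z$ is $C^{1/2}$ on each side of the front, and the traces of $U$ satisfy the Lax inequalities;
\item[(ii)] the defect vanishes outside $\Omega$, and \eqref{eq:CIhyp} holds in $\overline\Omega$;
\item[(iii)] $\Div\bar\TT=0$ everywhere, and $\Div(\bar E,\bar F)=0$ away from the front.
\end{itemize}
\end{definition}

\begin{propo}\label{p:main}
Every layer subsolution yields a single--shock solution with the same front, equal to $U$ outside $\Omega$. This solution is $C^\alpha$ on each side of the front and satisfies the energy equality away from it.
\end{propo}

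\begin{proof}
Add the function $Z'$ of Lemma \ref{l:CI}. The sum has zero defect and still satisfies (iii). It is therefore a weak solution which conserves energy away from the front. Since $Z'$ is continuous and vanishes on the front, the traces are unchanged. They satisfy the Rankine--Hugoniot and Lax conditions, so \eqref{eq:energy} holds across the front.
\end{proof}

\section{The existence of a subsolution}\label{s:ex}

\subsection{Basic outline}

We perturb the planar shock \eqref{eq:planar} for $t>0$. The set $\Omega$ will be a layer of width $\ell(t)$ behind the front, carrying a defect close to a multiple of $D_*$. The front will be corrugated with wavelength comparable to $\ell(t)$. Mass and momentum are balanced by a small simple wave outside the layer. The energy comes from the corrugation, as the next lemma shows.

From now on $u=u_+$ and $c=c_+$. The relative energy and its flux form the vector
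\[
H(U)=(H_0,H_1,H_2)(U)=(E,F)(U)-(E,F)(U_+)-\big(\TT(U)-\TT(U_+)\big)E'(U_+).
\]
By \eqref{eq:ent}, $H$ and $H'$ vanish at $U_+$.

\begin{lemma}\label{l:gain}
Let $\nu=(-\sigma,1,-q)$. For $(U_L,\sigma,q)$ near $(U_-,0,0)$, the equation $\TT(\UU)\nu=\TT(U_L)\nu$ has a unique solution $\UU(U_L,\sigma,q)$ near $U_+$. It is smooth, and
\[
H(\UU(U_-,\sigma,q))\cdot\nu=Aq^2-B\sigma^2+O(|\sigma|^3+|q|^3),\quad
A=\frac{uu_-^2[\rho]^2}{2\rho_+},\quad B=\frac{u(3c^2+u^2)[\rho]^2}{2\rho_+(c^2-u^2)} .
\]
\end{lemma}

\begin{proof}
The implicit function theorem applies by \eqref{eq:det}. For $U_L=U_-$ the equation reads
\begin{equation}\label{eq:RH}
\big(\TT(\UU)-\TT(U_+)\big)\nu=\big([\rho]\sigma,\ 0,\ [p]q\big).
\end{equation}
To first order, the increments of density and velocity are therefore
\[
\dot\rho=-\frac{2u[\rho]\sigma}{c^2-u^2},\qquad\rho_+\dot v_1=\frac{(c^2+u^2)[\rho]\sigma}{c^2-u^2},\qquad\rho_+\dot v_2=u_-[\rho]q .
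\]
Insert them into the quadratic part of $H_1$, which is $\frac u2\big(\rho_+|\dot v|^2+c^2\dot\rho^2/\rho_+\big)+c^2\dot\rho\,\dot v_1$.
\end{proof}

\subsection{Scales, outer flow and front}

Let $\eta>0$ be small. In this section constants do not depend on $\eta$. Fix a smooth function $\omega$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. For $t>0$ put
\begin{equation}\label{eq:scales}
L(t)=\frac1\eta+\int_t^\infty\frac{\omega(s/\eta)^2}{s^2}\,ds,\quad\ell=2^{-L},\quad\ep=\ell L^4,\quad
a=\frac{\omega(t/\eta)}{t}\,\ell L^2\sqrt{\frac{2\log2-4/L}{3A}} .
\end{equation}
Here $\ep$ will be the size of the defect and $a$ the slope of the corrugation. They are matched so that
\begin{equation}\label{eq:match}
(\ep\ell)'=3Aa^2 .
\end{equation}
We have $L\ge\max\{1/\eta,1/(2t)\}$, and $\ell^\beta L^n\lesssim\eta$ for any fixed $\beta>0$ and $n$. The function $\ep$ is nondecreasing.

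For a function of $t>0$, $X\in[0,1]$ and $y\in\R$, we write $f=\OO(b)$ if
\[
|\de_t^i\de_X^j\de_y^nf|\le C_{ijn}\,b\,L^{2i}\ell^{-n}\qquad\text{for all }i,j,n\ge0 .
\]
These bounds behave as usual under products and under composition with smooth functions. We have $\ell^{\pm1}=\OO(\ell^{\pm1})$, $\ep=\OO(\ep)$ and $a=\OO(\ell L^3)=\OO(\eta\ep)$. Finally let
\[
\kappa_1=\frac{(R_*)_{11}}{c^2-u^2},\qquad\kappa_2=(R_*)_{22}-c^2\kappa_1,\qquad g=\frac{\kappa_1}{12}\ep\ell^2,
\]
with $g=0$ for $t\le0$. Then $g$ is smooth, and $g''=\OO(\ep^2)$ is supported in $[0,\eta]$.

\begin{lemma}\label{l:outer}
Fix $T_*\ge1$ and one of the signs $\pm$. For small $\eta$ there are smooth solutions $U^-(t,x)$, $U^+(t,x)$ on $[-T_*,T_*]\times\R$ with $v_2=0$, and a smooth function $\varphi_0(t)$ vanishing for $t\le0$, such that along $x=\varphi_0(t)$
\begin{equation}\label{eq:outer}
m_1^+-m_1^-=\varphi_0'\,(\rho^+-\rho^-),\qquad S_{11}^+-S_{11}^--\varphi_0'\,(m_1^+-m_1^-)=g'' .
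\end{equation}
Along this curve $U^\pm-U_\pm$ and $\varphi_0'$ are $\OO(\ep^2)$. Each $C^n$ norm of $U^\pm-U_\pm$ is $O(\eta)$. For the chosen sign, $U^\pm=U_\pm$ outside the strip between the lines of slope $u_\pm+c_\pm$ through $(0,0)$ and $(\eta,\varphi_0(\eta))$. For the other sign, $U^\pm\equiv U_\pm$.
\end{lemma}

\begin{proof}
Eliminating $\varphi_0'$ leaves the equation $S_{11}^+-S_{11}^--(m_1^+-m_1^-)^2/(\rho^+-\rho^-)=g''$. Move the chosen state along the simple wave curve of the second family, on which $dm_1=\lambda_2\,d\rho$ and $dS_{11}=\lambda_2^2\,d\rho$. At the planar shock the left side vanishes and has derivative $\pm\lambda_2^2\ne0$. Hence this state and $\varphi_0'$ are smooth functions of $g''(t)$. Extend the state as a constant along the line of slope $\lambda_2>0$ through $(t,\varphi_0(t))$. Every derivative of $g''$ is $O(\eta)$, so these lines foliate $[-T_*,T_*]\times\R$ and the bounds follow.
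\end{proof}

Fix $\chi_0\in C_c^\infty((-1,1))$ with $\sum_j\chi_0^2(\cdot-j)=1$. Let $\varphi=0$ for $t\le0$, and for $t>0$ define
\[
\varphi=\varphi_0-\frac{\kappa_1\ep\ell}{6[\rho]}+\psi,\qquad\psi=a\sum_j\chi_0(L-j)\,2^{-j}\sin(2^jy),
\]
\[
X=\frac{x-\varphi}{\ell},\qquad\Omega=\{t>0,\ 0<X<1\}.
\]
Denote by $\langle\cdot\rangle$ the mean over $y\in[0,2\pi]$. Then
\begin{equation}\label{eq:front}
\psi=\OO(\eta\ep\ell),\quad\varphi-\varphi_0=\OO(\ep\ell),\quad\varphi_y=\OO(\eta\ep),\quad\varphi_t=\OO(\ep^2),\quad\langle\varphi_y^2\rangle=\tfrac12a^2 .
\end{equation}
In what follows $\de_t,\de_x,\de_y$ are the derivatives in the variables $(t,x,y)$. By \eqref{eq:front}, $\de_x$ and $\de_y$ map $\OO(b)$ to $\OO(b/\ell)$, while $\de_t$ maps it to $\OO(bL^2)\subset\OO(\eta b/\ell)$.

Outside the layer we set $Z=(U^-,N(U^-))$ to the left and $Z=(U^+,N(U^+))$ to the right. The right trace on the front will be $U^\sharp=\UU(U^-(t,\varphi),\varphi_t,\varphi_y)$. By Lemma \ref{l:outer} and \eqref{eq:front},
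\begin{equation}\label{eq:trace}
U^\pm(t,\varphi)=U_\pm+\OO(\ep^2),\qquad U^\sharp=\UU(U_-,0,\varphi_y)+\OO(\ep^2)=U_++\OO(\eta\ep).
\end{equation}
For $t\ge2\eta$ the simple wave has left the layer, and nothing in the layer depends on $t$. So it suffices to work with $0<t\le3\eta$.

\subsection{Mass and momentum}

For $\Phi=(\Phi_1,\Phi_2,\Phi_3)$ let $\mathcal L\Phi$ be the symmetric $3\times3$ matrix with entries
\begin{align*}
(\rho,m_2,S_{22})&=\de_x^2\Phi,& m_1&=-\de_x(\de_t\Phi_1+\de_y\Phi_2),\\
S_{12}&=-\de_x(\de_t\Phi_2+\de_y\Phi_3),& S_{11}&=\de_t^2\Phi_1+2\de_t\de_y\Phi_2+\de_y^2\Phi_3 .
\end{align*}
Then $\Div\mathcal L\Phi=0$. In $\Omega$ we take $\bar\TT=\TT(U^-)+\mathcal L\Phi$, where $\Phi=\Phi^0+\Phi^1+\Phi^2$ is chosen as follows.

\emph{The background.} Let $\Phi^0(t,x)$ solve $\de_x^2\Phi^0=(\rho^+-\rho^-,0,p^+-p^-)$, with
\[
\Phi^0=\frac{\ep\ell^2}{12}(\kappa_1,0,-\kappa_2),\qquad\de_x\Phi^0=\frac{\ep\ell}6\Big(0,0,\kappa_2+\kappa_1\frac{[p]}{[\rho]}\Big)\qquad\text{on }x=\varphi_0 .
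\]
Differentiating $\de_x\Phi_1^0=0$ and $\Phi^0_1=g$ along this curve and using \eqref{eq:outer}, we find there $-\de_x\de_t\Phi_1^0=m_1^+-m_1^-$ and $\de_t^2\Phi_1^0=S_{11}^+-S_{11}^-$. The conservation laws for $U^\pm$ extend both identities to all $x$. Hence $\mathcal L\Phi^0=\TT(U^+)-\TT(U^-)$.

\emph{The main part.} Let $w=X(1-X)$ and
\[
\Phi^1=\ep\ell^2\,W(X)\,(-\kappa_1,0,\kappa_2),\qquad W=\tfrac16(1-X)^3-\tfrac1{12}(1-X)^4 .
\]
Then $W''=w$, $W(0)=\frac1{12}$ and $W'(0)=-\frac16$. Taylor expansion of $\Phi^0$ about $x=\varphi_0$ and the definition of $\varphi$ give
\begin{equation}\label{eq:jets}
\Phi^0+\Phi^1=\OO(\eta\ep\ell^2),\qquad\de_x(\Phi^0+\Phi^1)=\OO(\eta\ep\ell)\qquad\text{at }X=0 .
\end{equation}

\emph{The correction.} Let $\Phi^2$ be $(1-X)^3$ times the quadratic polynomial in $X$ for which
\[
\Phi=\de_x\Phi=0,\qquad\de_x^2\Phi=(\rho,m_2,S_{22})(U^\sharp)-(\rho,m_2,S_{22})(U^-)\qquad\text{at }X=0 .
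\]
By \eqref{eq:trace} and \eqref{eq:jets}, $\Phi^2=\OO(\eta\ep\ell^2)$.

Extend $\Phi$ by $0$ for $X<0$ and by $\Phi^0$ for $X>1$. The extension is locally $C^{1,1}$, so $\Div\bar\TT=0$ for $t>0$. At $X=1$ we have $\bar\TT=\TT(U^+)$. At $X=0$, the symmetric matrix $\bar\TT-\TT(U^\sharp)$ has vanishing $(t,y)$--block and annihilates $\nu=(-\varphi_t,1,-\varphi_y)$. It is therefore zero. Thus the stress defect $R$ vanishes at $X=0$ and at $X=1$.

Inside the layer, $\bar\TT=\TT(U^+)+\mathcal L(\Phi^1+\Phi^2)$. Since $\Phi^1$ depends on $y$ only through $X$, we obtain
\begin{equation}\label{eq:inside}
U=U^+-\ep w\,(\kappa_1,0,0)+\OO(\eta\ep),\qquad\bar S=S(U^+)+\ep w\operatorname{diag}(0,\kappa_2)+\OO(\eta\ep).
\end{equation}
At $U_+$, with $m$ fixed, $\de_\rho S=\operatorname{diag}(c^2-u^2,c^2)$ and $\de_\rho F=(c^2-u^2)v_+$. By the choice of $\kappa_1$ and $\kappa_2$,
\begin{equation}\label{eq:R}
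R=\ep wR_*+\OO(\eta\ep),\qquad F(U)+\ep wR_*v_+=F(U^+)+\OO(\eta\ep).
\end{equation}

\subsection{Energy}

As a first approximation take
\[
\bar E^0=E(U)+\tfrac12\tr R+\big(1-\tfrac12\tr R_*\big)\ep w,\qquad\bar F^0=F(U)+\ep wR_*v_+ .
\]
Then $\bar E^0-E(U)=\ep w+\OO(\eta\ep)$. If $\gamma=2$, then $\tr R_*=2$ and $\bar E^0=\frac12\tr\bar S$, as required. Since $U^+$ conserves energy, \eqref{eq:inside} and \eqref{eq:R} give
\[
r^0:=\Div(\bar E^0,\bar F^0)=\OO(\eta\ep/\ell).
\]
We compute the mean of $r^0$. The vector field
\[
\hat H=(\bar E^0,\bar F^0)-(E,F)(U^+)-\big(\bar\TT-\TT(U^+)\big)E'(U_+)
\]
has divergence $r^0$. It vanishes at $X=1$ and equals $H(U^\sharp)-H(U^+)$ at $X=0$. By \eqref{eq:trace} and Lemma \ref{l:gain},
\[
\hat H\cdot\nu=A\varphi_y^2+\OO(\ep^3)\quad\text{at }X=0 .
\]
Its time component is $\hat H_0=\bar E^0-E(U)+H_0(U)-H_0(U^+)=\ep w+\OO(\eta\ep)$. The divergence theorem gives $\langle\int_\varphi^{\varphi+\ell}r^0dx\rangle=-b'(t)$, where
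\[
b(t)=\int_0^t\langle\hat H\cdot\nu\rangle\big|_{X=0}\,ds-\Big\langle\int_\varphi^{\varphi+\ell}\hat H_0\,dx\Big\rangle
=\int_0^t\frac{Aa^2}2\,ds-\frac{\ep\ell}6+\OO(\eta\ep\ell).
\]
Here we used that $\ep$ is nondecreasing and $\ep^2\lesssim\eta\ell$. By \eqref{eq:match} the two main terms cancel, so $b=\OO(\eta\ep\ell)$. In other words, the corrugation supplies the energy of the layer up to a small error.

We store this error in the shear component of the defect. Fix $\zeta\in C_c^\infty((\frac14,\frac34))$ with $\int\zeta=1$, and let
\[
k^1(t,x)=\frac b\ell\,\zeta\Big(\frac{x-\varphi_0}\ell\Big)=\OO(\eta\ep).
\]
This function vanishes near $X=0$ and $X=1$. Put $\bar E=\bar E^0+k^1$ and add $2k^1$ to $\bar S_{22}$. This respects the constraint for $\gamma=2$. It also preserves $\Div\bar\TT=0$, because $k^1$ does not depend on $y$.

Now $r=r^0+\de_tk^1=\OO(\eta\ep/\ell)$, and $\bar r=\int_\varphi^{\varphi+\ell}r\,dx=\OO(\eta\ep)$ has zero mean in $y$. Define $\bar F=\bar F^0+G$, where
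\[
G_2=-\frac{6w}\ell\int_0^y\bar r\,dy',\qquad G_1=\varphi_yG_2-\int_0^X(\ell r-6w\bar r)\,dX' .
\]
Then $\dv G=-r$, so $\Div(\bar E,\bar F)=0$ in $\Omega$. Since $\int_0^16w\,dX=1$, $G$ vanishes at $X=0$ and at $X=1$. Near any given time, $\bar r$ has period at most $4\pi\ell$ in $y$. Hence $G=\OO(\eta\ep)$.

We now check Definition \ref{d:sub}. By \eqref{eq:Dstar} and \eqref{eq:R}, $D-\ep wD_*=\OO(\eta\ep)$, and this function vanishes at $X=0$ and $X=1$. The bound on its $X$--derivative gives
\[
|D-\ep wD_*|\lesssim\eta\,\ep w,\qquad\text{hence}\qquad0\le k\lesssim\ep,\quad|D-kD_*|\lesssim\eta k .
\]

For the H\"older bounds, let $f$ be either $Z-(U^+,N(U^+))$ on $\{x\ge\varphi\}$ or $\nabla(\varphi-\varphi_0)$. Both vanish for $t\le0$, where we put $\ell=0$. For $t>0$, in the variables $(t,x-\varphi,y)$, they satisfy $|f|\lesssim\ell L^4$ and $|\nabla f|\lesssim L^4$. Fix $\beta<1$ and take two points at distance $d$. If $d\ge\ell$ at both points, then $|f|\lesssim\eta\ell^\beta\le\eta d^\beta$ at both. Otherwise $L$ varies by at most $1$ between them, and the increment of $f$ is $\lesssim L^4d\lesssim\eta d^\beta$. So the $C^\beta$ seminorm of $f$ is $O(\eta)$. In particular $\varphi\in C^{1,\beta}$ for every $\beta<1$, and \eqref{eq:CIhyp} holds for small $\eta$.

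The Lax inequalities follow from \eqref{eq:front} and \eqref{eq:trace}. The equations hold across $X=1$ by continuity. They hold across $t=0$ because $Z$ is bounded and continuous in time with values in $L^1_{\rm loc}$. Thus $Z$ is a layer subsolution, $2\pi$--periodic in $y$.

\subsection{Construction of the initial data}

\begin{proof}[Proof of Theorem \ref{t:planar}(a)]
We may assume $T_*\ge1$. Choose the sign $+$ in Lemma \ref{l:outer}. The subsolution then equals the planar shock for $t\le0$, and Proposition \ref{p:main} gives a solution with the stated properties. Its translates in $y$ have the same datum. Since $\varphi(\eta/4,\cdot)$ is periodic and not constant, all sufficiently small translates are different.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix any planar Lax shock and let $U^c,T_1,d_0$ be given by Lemma \ref{l:cw}. Choose the sign $-$ and $T_*=T_1+1$ in Lemma \ref{l:outer}, with $\eta$ small and $T_1+\eta<T+\delta_0$. For $t\ge2\eta$ the subsolution is stationary and equals $U_\pm$ outside the layer. It therefore extends to all later times. Apply Proposition \ref{p:main}, translate time by $T_1$, and call the result $\tilde U$.

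For $t\le T_1$ and $x<0$, $\tilde U$ is a smooth simple wave, which equals $U_-$ unless $x\le(u_-+c_-)(t-T_1)$. For $t\ge T_1$ it equals $U_+$ on $x>d_0/4$. Define $U=\tilde U$ on
\[
\{0\le t\le T_1,\ x<(u_--c_-)(t-T_1)\}\ \cup\ \{t\ge T_1,\ x<d_0/2\},
\]
and $U=U^c$ elsewhere. By Lemma \ref{l:cw}(iii), the two solutions are glued across constant states. So $U$ is a global admissible solution which is smooth for $t<T$ and satisfies (ii)--(iv). It does not depend on $y$ for $t\le T_1$. We take $U(0,\cdot)$ as the initial datum. As before, the small translates of $U$ in $y$ are pairwise different at time $T_1+\eta/4$.
\end{proof}

\section{Fronts of bounded curvature}\label{s:un}

We prove Theorem \ref{t:planar}(b). Integrals in $y$ are means over a period. Extend the solution to $t<0$ by the planar shock, and suppose it is not planar on all of $[0,T_*]$. After a translation, $t=0$ is the last time up to which it is planar. At that time $\varphi=\varphi_y=0$, and $\varphi_t=0$ by the Rankine--Hugoniot conditions. On a short interval $[0,t_1]$, the gradient $\nabla\varphi=(\varphi_t,\varphi_y)$ is therefore small and the traces are close to $U_\pm$.

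\subsection{The energy estimate}

The relative energy inequalities with respect to $U_\pm$ give $U=U_\pm$ for $\pm x>Ct$. Because $u_->c_-$, the energy relative to $U_-$ can only leave $\{x<\varphi\}$ through the front. So $U=U_-$ there, and the right trace is $\UU(U_-,\varphi_t,\varphi_y)$.

In this section $X=x-\varphi$ and $W=U-U_+$ for $X>0$. Put
\[
\mathcal E(t)=\iint|W|^2\,dX\,dy,\qquad Y(t)=\int_{-\infty}^t\!\int|\nabla\varphi|^2\,dy\,dt' .
\]
The hypothesis on the shock says exactly that $A/B<c^2-u^2$. Fix $\sqrt{A/B}<\sigma_0<\dots<\sigma_4<\sqrt{c^2-u^2}$. For $A/\sigma_0^2<C_0<B$, the quadratic form $C_0(\sigma_0^2q^2-\sigma^2)-(Aq^2-B\sigma^2)$ is positive definite. Integrating $\Div H(U)\le0$ over $\{x>\varphi\}$ and using Lemma \ref{l:gain}, we obtain for small $t_1$
\begin{equation}\label{eq:rel}
\mathcal E(t)+Y(t)\lesssim\int_{-\infty}^t\!\int(\sigma_0^2\varphi_y^2-\varphi_t^2)\,dy\,dt',\qquad t\le t_1 .
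\end{equation}
In particular $\mathcal E\lesssim Y$, so $Y>0$ on $(0,t_1]$. We may assume $Y(t_1)\le1/e$.

Let $K$ be large. Below, constants do not depend on $K$. Let $s$ maximize $e^{Kt}\log Y(t)$ on $(0,t_1]$, and put
\[
\mu=|\log Y(s)|\ge1,\qquad\Lambda=K\mu .
\]
For large $K$ we have $s\le t_1/2$. Since $e^{-\tau}\ge1-\tau$, we also have $Y(t)\le Y(s)e^{\Lambda(t-s)}$ for $t\le t_1$. Pass to the variables $\Lambda(t-s,x,y)$, keeping the notation. The equations and \eqref{eq:rel} are unchanged. With $Y_0=Y(0)\ge e^{-\mu}$, we now have for $t\le2$
\begin{equation}\label{eq:resc}
\mathcal E(t)+Y(t)\lesssim Y_0e^t,\qquad|\varphi_{yy}|\lesssim\Lambda^{-1},\qquad W=0\text{ for }X\ge C\Lambda .
\end{equation}

Take $\omega\in C_c^\infty((-t_2-1,2))$ with $0\le\omega\le1$, equal to $1$ on $[-t_2,1]$ and nonincreasing on $[1,2]$. Let $g_1=\omega\varphi_y$, $g_2=\omega\varphi_t$ and $g_3=\omega'\varphi_y$. Integrate \eqref{eq:rel} against $-(\omega^2)'$ over $[1,2]$. This gives $Y_0\le C(\sigma_0^2\|g_1\|_2^2-\|g_2\|_2^2)+Ce^{-t_2}Y_0$, and we fix $t_2$ large enough to absorb the last term.

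Let $(\tau,\xi)$ be dual to $(t,y)$, and for a large number $n$ let
\[
\Gamma_i=\{|\tau|\le\sigma_i|\xi|\}\cup\{|(\tau,\xi)|\le in\},\qquad i=1,\dots,4 .
\]
Since $\de_tg_1-\de_yg_2=g_3$, outside $\Gamma_1$ we have $|\hat g_1|\le|\hat g_2|/\sigma_1+C|\hat g_3|/n$. Hence $\sigma_0^2|\hat g_1|^2-|\hat g_2|^2\le Cn^{-2}|\hat g_3|^2$ there, and $\|g_3\|_2^2\lesssim Y_0$. Let $P$ be a Fourier multiplier whose symbol is even, nonnegative, of order zero, equal to $1$ on $\Gamma_1$ and supported in $\Gamma_2$. Fixing $n$ large, we conclude that
\begin{equation}\label{eq:lower}
Y_0\lesssim\iint g_1\,Pg_1=-\iint\varphi f,\qquad f:=\omega P(\omega\varphi_{yy}).
\end{equation}

\subsection{The dual problem}

We bound the right side of \eqref{eq:lower} by testing the Euler system with a solution of
\begin{equation}\label{eq:dual}
\begin{aligned}
\Box\chi:=(\de_t+u\de_X)^2\chi-c^2(\de_X^2+\de_y^2)\chi&=0&&\text{for }X>0,\\
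\chi_{tt}+2u\chi_{tX}-uu_-\chi_{yy}&=f&&\text{for }X=0 .
\end{aligned}
\end{equation}
We may assume that $f$ is smooth: mollify $\omega\varphi_{yy}$ in its definition and pass to the limit in the final estimate.

For $\Re z\le-\frac12$, the function $e^{zt-\kappa X+i\xi y}$ solves the first equation if
\[
\kappa=\frac{-uz+c\sqrt{z^2+(c^2-u^2)\xi^2}}{c^2-u^2},
\]
with the principal square root. Then $\Re\kappa\gtrsim1$. The symbol of the boundary operator is
\[
\Delta=z^2-2uz\kappa+uu_-\xi^2=\big(1-u^2/c^2\big)(z-u\kappa)^2+u(u_--u)\xi^2 .
\]
Factoring this sum of squares gives $|\Delta|\gtrsim|\Re(z-u\kappa)|^2\gtrsim(1+\Re\kappa)^2$. Define $e^{t/2}\chi$ by applying the multiplier $e^{-\kappa X}/\Delta$, at $z=-\frac12+i\tau$, to $e^{t/2}f$. Then $\chi$ solves \eqref{eq:dual}. The multiplier is holomorphic and bounded in $\Re z\le-\frac12$, so $\chi=0$ for $t\ge2$ by the Paley--Wiener theorem.

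We claim that all second derivatives in $(t,X,y)$ satisfy
\begin{equation}\label{eq:chi}
|\nabla^2\chi|\lesssim\Lambda^{-1}e^{-t/2}\,\vartheta(X),\qquad\vartheta(X)=1+\log_+(1/X).
\end{equation}
They correspond to multipliers $M_X$ of the form $e^{-\kappa X}/\Delta$ times a quadratic monomial in $z,\kappa,\xi$. Let $P_1$ be a multiplier of order zero, equal to $1$ on $\Gamma_3$ and supported in $\Gamma_4$.

On $\Gamma_4$, $\kappa$ is a symbol of order one with $\Re\kappa\gtrsim1+|(\tau,\xi)|$. So the dyadic piece of $M_XP_1$ at frequency $2^j$ has a kernel of $L^1$ norm $\lesssim e^{-2^jX/C}$. Each dyadic piece of $e^{t/2}f$ is $O(\Lambda^{-1})$ in $L^\infty$, by \eqref{eq:resc} and because $e^{t/2}\omega P$ is a pseudodifferential operator of order zero. Summing over $j\ge0$ gives $C\Lambda^{-1}\vartheta(X)$.

For the remaining part, note that the supports of $1-P_1$ and $P$ are conically separated. The kernel of $(1-P_1)e^{t/2}\omega P\omega$ is therefore a Schwartz function of $(t,y-y')$, uniformly in $t'\in\operatorname{supp}\omega$. This remains true after applying $M_X$, whose derivatives grow at most polynomially, uniformly in $X$. This part is $O(\Lambda^{-1})$, and \eqref{eq:chi} follows.

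Now test $\Div(\TT(U)-\TT(U_+))=0$ in $\{x>\varphi\}$ with
\[
\Psi=(-\chi_t-2u\chi_X,\ \chi_X,\ \chi_y)(t,x-\varphi,y).
\]
We have $\TT(U)-\TT(U_+)=\TT'(U_+)W+O(|W|^2)$, and a direct computation gives
\[
\TT'(U_+)W:\nabla\Psi=-(\rho-\rho_+)\,\Box\chi+O\big(|W||\nabla\varphi||\nabla^2\chi|\big).
\]
By \eqref{eq:RH} and an integration by parts, the term on the front is
\[
\iint\big([\rho]\varphi_t(-\chi_t-2u\chi_X)+[p]\varphi_y\chi_y\big)\,dy\,dt=[\rho]\iint\varphi f .
\]
Together with \eqref{eq:lower} and \eqref{eq:chi}, this yields
\[
Y_0\lesssim\Lambda^{-1}\int_{-\infty}^2e^{-t/2}\iint\big(|W|^2+|W||\nabla\varphi|\big)\vartheta(X)\,dX\,dy\,dt .
\]
In the first term split the integral at $X=e^{t-2-\mu}$. Since $W$ is bounded and $e^{-\mu}\le Y_0$, \eqref{eq:resc} gives $\iint|W|^2\vartheta\lesssim Y_0e^t(\mu+|t|)$. For the second term, the Cauchy--Schwarz inequality on $X\le C\Lambda$ gives $\iint|W||\nabla\varphi|\vartheta\lesssim\Lambda^{1/2}(\mathcal E+Y')$. Integrating in time and using \eqref{eq:resc} again, we obtain
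\[
Y_0\lesssim\big(\mu\Lambda^{-1}+\Lambda^{-1/2}\big)Y_0\lesssim K^{-1/2}Y_0 .
\]
Since $Y_0>0$, this is false for large $K$. Theorem \ref{t:planar}(b) is proved. \qed

\end{document}
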